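# Unconditional uniqueness for the Benjamin–Ono equation: failure in $L^2$, and a Green identity that restores it

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Benjamin–Ono equation is globally well posed in $H^s$ for $s>-\frac12$, and its nonlinearity is an ordinary distribution for $s\ge0$. Mosincat and Pilod suggested that distributional solutions in $C_tH^s$ are unique for every $s>0$, and possibly for $s=0$. We show that this is false on both the line and the circle: every smooth datum has infinitely many distributional solutions in $C_tH^{s_0}$, for an explicit $s_0>0$. On the circle, any two $L^2$ functions with the same mean are joined by a solution in $C_tL^2$. In contrast, solutions that satisfy a resolvent identity at all large spectral parameters are unique in $C_tH^s$ for every $s>-\frac12$. Verifying that identity gives uniqueness of distributional solutions in $C_tL^2\cap L^3_{t,x}$, and in $C_tH^s$ for $s>(\sqrt{57}-7)/8\approx0.069$.

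## 1. Introduction

Let $\mathbb M$ be $\mathbb R$ or $\mathbb T=\mathbb R/2\pi\mathbb Z$, and let $D=-i\partial_x$. We study real solutions of
$$u_t=\partial_x\big(|D|u-u^2\big).\tag{BO}$$
A *weak solution* on $[0,T]$ is a real $u\in C([0,T];L^2)$ such that
$$u(t)=u(0)+\int_0^t\partial_x(|D|u-u^2)\,dt'\quad\text{in }H^{-2}.$$
Since $u^2\in C_tL^1$, this is the usual notion of distributional solution, and it is equivalent to the Duhamel formulation.

### Known results

We use the following well-posedness theorem [1, 11, 13, 14, 19].

**(WP)** Real $H^\infty$ data have global solutions in $C^\infty(\mathbb R;H^\infty)$. For every $s>-\frac12$, the solution map extends to a jointly continuous map $(t,f)\mapsto\Phi_tf$ from $\mathbb R\times H^s$ to $H^s$.

We call $\Phi_tf$ the *canonical* solution. *Unconditional uniqueness* in $H^s$, $s\geq 0$, means that there is no other weak solution in $C([0,T];H^s)$ with the same datum. It has been proved in the following ranges.

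| Authors | Range | Domain |
|---|---|---|
| Burq–Planchon [5] | $s\ge1/2$ | $\mathbb R$ |
| Molinet–Pilod [20] | $s>1/4$; $\ s\ge1/2$ | $\mathbb R$; $\ \mathbb T$ |
| Kishimoto [16] | $s>1/6$ | $\mathbb T$ |
| Mosincat–Pilod [22] | $s>3-\sqrt{33/4}\approx0.128$ | $\mathbb R$ and $\mathbb T$ |

Molinet and Zhu [21] have announced the range $s>1/10$ on $\mathbb R$.

Mosincat and Pilod [22] "speculate that BO is unconditionally well-posed down to $L^2$, possibly missing the end-point $s=0$". The $L^2$ statement is true for KdV [2, 26]. On the line it is also true when $|D|$ is replaced by $|D|^\alpha$ with $55/38<\alpha\le2$ [21]. Earlier non-uniqueness results for equations of this kind [6, 12] concern solutions whose nonlinearity is not integrable and has to be given a generalized meaning.

### New results

Fix $T>0$. The main theorem answers the question of [22] in the negative, in both its endpoint and non-endpoint forms.

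**Theorem 1 (non-uniqueness).** *Let $s_0=10^{-5}$.*

*(a) On $\mathbb R$ and on $\mathbb T$, every real $f\in H^\infty$, including $f=0$, is the initial value of infinitely many weak solutions in $C([0,T];H^{s_0})$.*

*(b) For any real $f_0,f_1\in L^2(\mathbb T)$ with the same mean, there is a weak solution with $u(0)=f_0$ and $u(T)=f_1$. In particular, uniqueness fails for every datum in $L^2(\mathbb T)$.*

So the equation alone does not select the canonical solution. An identity for the resolvent of the Lax operator does. We call the curves satisfying it *Green solutions* (Definition 2.1).

**Theorem 2 (Green solutions are unique).** *Let $s>-\frac12$. On $\mathbb R$ and on $\mathbb T$, a real curve $u\in C([0,T];H^s)$ is a Green solution if and only if $u(t)=\Phi_tu(0)$ for all $t$.*

**Theorem 3 (uniqueness of weak solutions).** *Let $u$ be a weak solution on $\mathbb R$ or $\mathbb T$. Assume either*

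*(a) $u\in L^3([0,T]\times\mathbb M)$, or*

*(b) $u\in C([0,T];H^s)$ for some $s>s_1:=(\sqrt{57}-7)/8=0.0687\ldots$*

*Then $u$ is a Green solution, and hence $u(t)=\Phi_tu(0)$.*

The threshold for unconditional uniqueness is therefore strictly positive and smaller than $1/14$. We do not determine it, and neither $s_0$ nor $s_1$ has been optimized.

### Methods and credit

Green solutions were introduced for KdV by Killip, Murphy and Vişan [15]. Our starting point is the idea of Ouyang [24] that such an identity, imposed at all large spectral parameters and compared across parameters, determines a rough trajectory without any auxiliary spacetime bound. For (BO), combining the parameters yields a transport equation that is triangular in frequency. This equation is related to Gérard's explicit formula [10] and resembles Simon's $A$-equation [25]. The Lax pair is classical [3, 9, 23], and the function $m_\kappa$ below is used in [14].

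Lemma 2.2 computes the failure of the Green identity for an approximate solution: the error in the equation is paired with a function as singular as $u$ itself. Theorem 3 follows by showing that this pairing vanishes in the limit. The proof uses a commutator argument as in [7] and short-time estimates in the spirit of [17, 21].

In $C_tL^2$ the error is only known to be small in $L^1$, so the pairing need not vanish. This suggests building counterexamples from concentrated wave packets. We do so by convex integration [8], with intermittent moving blocks and temporal correctors as in [4, 18]. In one dimension there is no pressure, and a wave packet can cancel an error of only one sign. The main new device in Section 4 is a travelling corrector that keeps the error nonnegative at a small cost in $L^1$.

**Notation.** We write $f(x)=\int\hat f(\xi)e^{ix\xi}d\xi$, where $d\xi$ is counting measure on $\mathbb Z$ if $\mathbb M=\mathbb T$. Let $\Pi$ be the projection onto frequencies $\xi>0$. Put $H^r_+=\Pi H^r$, $u_+=\Pi u$ and $u_-=u-u_+$.

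## 2. Green solutions

### 2.1 The Green identity

It suffices to prove Theorem 2 for $-\frac12<s\le0$. Choose $r$ with $\frac14-\frac s2<r<\frac12$. The Sobolev product law gives $|\langle u,|f|^2\rangle|\lesssim\|u\|_{H^s}\|f\|_{H^r}^2$. Hence, for real $u\in H^s$,
$$L_uf=Df-\Pi(uf)$$
defines a self-adjoint operator on $L^2_+$ with form domain $H_+^{1/2}$. Moreover, for $u$ in a bounded subset of $H^s$ there is $\kappa_0\ge2$ such that, as forms,
$$\tfrac12(D+\kappa)\le L_u+\kappa\le\tfrac32(D+\kappa)\qquad(\kappa\ge\kappa_0).$$
Thus $L_u+\kappa:H^{1/2}_+\to H_+^{-1/2}$ is invertible, and its inverse depends continuously on $u$. Also $\|f\|_{H^{-1/2}}\simeq\|(L_u+\kappa_0)^{-1/2}f\|_2$ on $H_+^{-1/2}$. Therefore, uniformly on the bounded set,
$$\|\varphi(L_u)f\|_{H^{-1/2}}\lesssim\sup|\varphi|\;\|f\|_{H^{-1/2}}.\tag{2.1}$$

Define
$$m_\kappa=(L_u+\kappa)^{-1}u_+\in H_+^{1/2}.$$
The Green identity is
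$$\partial_tm_\kappa=i\partial_x^2m_\kappa-2\kappa\,\partial_xm_\kappa+2(1+m_\kappa)\,\partial_xu_+.\tag{2.2}$$
The product makes sense because both factors have nonnegative frequencies. To be precise, let $\Xi\ge1$ and $\mathcal H=L^2((0,\Xi],d\xi)$. For $f,g\in H_+^{-1/2}$ put
$$B(f,g)(\xi)=\int_{0<\eta<\xi}i\eta\,\hat f(\eta)\,\hat g(\xi-\eta)\,d\eta .$$
By Cauchy–Schwarz,
$$\sup_{0<\xi\le\Xi}|B(f,g)(\xi)|\le\Xi\,\|\hat f\|_{\mathcal H}\|\hat g\|_{\mathcal H}.\tag{2.3}$$

**Definition 2.1.** A real curve $u\in C([0,T];H^s)$ is a *Green solution* if there is $\kappa_1\ge\kappa_0$ such that, for all $\kappa\ge\kappa_1$, $\Xi\ge1$ and $t\in[0,T]$,
$$\hat m_\kappa(t)-\hat m_\kappa(0)=\int_0^t\Big[-i\xi^2\hat m_\kappa+2i\xi\,(\hat u_+-\kappa\hat m_\kappa)+2B(u_+,m_\kappa)\Big]dt'\quad\text{in }\mathcal H.\tag{2.4}$$
On $\mathbb T$ we also require the mean of $u(t)$ to be constant.

**Lemma 2.2 (defect formula).** *Let $u\in C^1_tH^\infty$ and $E\in C_tH^\infty$ be real, with $u_t=\partial_x(|D|u-u^2-E)$. Let $\kappa\ge\kappa_0$, $m=m_\kappa$ and $\psi=1+m$. Then*
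$$m_t-im_{xx}+2\kappa m_x-2\psi\,\partial_xu_+=-(L_u+\kappa)^{-1}\Pi(\psi E_x).\tag{2.5}$$

*Proof.* By elliptic bootstrapping, $L_u+\kappa:H^{k+1}_+\to H^k_+$ is invertible for every $k\ge0$. Hence $m\in C^1_tH^\infty$. Set
$$A=D+\kappa-u,\qquad\mathcal P_0=\partial_t-i\partial_x^2+2\kappa\partial_x,\qquad\mathcal P_\pm=\mathcal P_0\mp2(\partial_xu_\pm).$$
Direct calculation gives the operator identities
$$[\mathcal P_0,A]=-u_t+iu_{xx}-2u_x(D+\kappa),$$
$$2(\partial_xu_-)A+2A(\partial_xu_+)=2u_x(D+\kappa)-2uu_x-2i(\partial_x^2u_+).$$
Since $iu_{xx}-2i\partial_x^2u_+=\partial_x|D|u$, their sum is
$$\mathcal P_-A-A\mathcal P_+=-u_t+\partial_x(|D|u-u^2)=E_x.$$

Apply this identity to $\psi$ and then apply $\Pi$. By the definition of $m$, we have $A\psi=\kappa+n$ with $n\in H^\infty$ and $\Pi n=0$. Since $\partial_xu_-$ also has no positive frequencies, $\Pi\mathcal P_-A\psi=0$. On the other hand $\mathcal P_+\psi\in H^\infty_+$, so $\Pi A\mathcal P_+\psi=(L_u+\kappa)\mathcal P_+\psi$. The left side of (2.5) is $\mathcal P_+\psi$, and the claim follows. ∎

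### 2.2 Proof of Theorem 2

By Lemma 2.2 with $E=0$, smooth solutions satisfy (2.4). By (WP), a canonical solution is a limit of smooth solutions in $C([0,T];H^s)$, and one $\kappa_0$ serves the whole sequence. Every term of (2.4) is continuous under this convergence. So canonical solutions are Green solutions.

It remains to show that two Green solutions $u^1,u^2$ with the same datum coincide. Fix $\Xi$ and a threshold $\kappa_1$ that serves both. The spectra of the operators $L_{u^j(t)}$ lie in $\Sigma=[1-\kappa_1,\infty)$.

**Step 1: combining the spectral parameters.** Let $\mathcal X$ be the Banach space of continuous functions $\varphi$ on $\Sigma$ such that $(z+\kappa_1)\varphi(z)$ has a finite limit at infinity, with norm $\sup|(z+\kappa_1)\varphi|$.

The functions $r_\kappa(z)=(z+\kappa)^{-1}$, $\kappa\ge\kappa_1$, span a dense subspace of $\mathcal X$. Indeed, $(z+\kappa_1)r_\kappa=1+(\kappa_1-\kappa)r_\kappa$. The closed span of $1$ and the $r_\kappa$ in $C(\Sigma\cup\{\infty\})$ is an algebra, because
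$$r_\kappa r_{\kappa'}=\frac{r_\kappa-r_{\kappa'}}{\kappa'-\kappa}.$$
The Stone–Weierstrass theorem now gives the density.

For $u=u^j$ put $M_\varphi(t)=\varphi(L_{u(t)})u_+(t)$. By (2.1), both $M_\varphi$ and $M_{z\varphi}$ are bounded in $H^{-1/2}$ by $C\|\varphi\|_{\mathcal X}$, uniformly in $t$. We claim that for every $\varphi\in\mathcal X$ they are continuous in $t$ and
$$\hat M_\varphi(t)-\hat M_\varphi(0)=\int_0^t\Big[-i\xi^2\hat M_\varphi+2i\xi\,\hat M_{z\varphi}+2B(u_+,M_\varphi)\Big]dt'.\tag{2.6}$$
For $\varphi=r_\kappa$ this is (2.4), since $zr_\kappa=1-\kappa r_\kappa$. The general case follows by linearity, density and (2.3).

**Step 2: a transport equation.** Fix $\chi\in C_c(\mathbb R)$ with $\chi(0)=1$. For $n\ge1$ and $\theta\in\mathbb R$ take $\varphi(z)=\chi(z/n)e^{i\theta z}$, and denote the resulting function by $M^j_n(t,\theta)$. By (2.1) it is bounded in $H^{-1/2}$ uniformly in $n,t,\theta$. Note that $z\varphi=-i\partial_\theta\varphi$.

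By (2.6), the difference $W_n=\hat M^1_n-\hat M_n^2$ is a $C^1$ function of $(t,\theta)$ with values in $\mathcal H$. For fixed $n$ its derivatives are bounded. It satisfies $W_n(0,\theta)=0$ and
$$(\partial_t-2\xi\partial_\theta+i\xi^2)W_n=Q_n:=2B(u^1_+-u^2_+,M^1_n)+2B(u^2_+,M^1_n-M^2_n).$$

**Step 3: Gronwall's inequality.** Let $\delta(t)=\sup_{n,\theta}\|W_n(t,\theta)\|_{\mathcal H}$. This function is bounded and lower semicontinuous. Since $\chi(L_u/n)\to1$ strongly on $H_+^{-1/2}$, taking $\theta=0$ gives
$$\|\hat u^1_+(t)-\hat u^2_+(t)\|_{\mathcal H}\le\delta(t).$$
By (2.3), it follows that $|Q_n(t,\theta,\xi)|\le C\delta(t)$, with $C$ independent of $n$, $t$, $\theta$ and $\xi\in(0,\Xi]$.

The operators $V(t)W(\theta,\xi)=e^{-it\xi^2}W(\theta+2t\xi,\xi)$ form a strongly continuous group on $L^2(\mathbb R\times(0,\Xi],e^{-|\theta|}d\theta\,d\xi)$, with generator $2\xi\partial_\theta-i\xi^2$. They preserve the $L^\infty$ norm. Duhamel's formula $W_n(t)=\int_0^tV(t-t')Q_n(t')\,dt'$ therefore gives
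$$|W_n(t,\theta,\xi)|\le C\int_0^t\delta(t')\,dt'\qquad\text{for a.e. }(\theta,\xi).$$
Take the $\mathcal H$ norm and use continuity in $\theta$. This yields $\delta(t)\le C\,\Xi^{1/2}\int_0^t\delta$, so $\delta\equiv0$.

As $\Xi$ is arbitrary, $u^1_+=u^2_+$. Both solutions are real, and on $\mathbb T$ they have the same mean. Hence $u^1=u^2$. ∎

## 3. Proof of Theorem 3

### 3.1 Reduction to the defect, and case (a)

Let $u$ be a weak solution. On $\mathbb T$ its mean is constant. Let $\eta_\varepsilon\ge0$ be a spatial mollifier supported in $[-\varepsilon,\varepsilon]$, and write $\tau_yu=u(\cdot-y)$. Then $u^\varepsilon=\eta_\varepsilon*u$ satisfies the hypotheses of Lemma 2.2 with
$$E^\varepsilon=\eta_\varepsilon*(u^2)-(u^\varepsilon)^2=\frac12\iint\eta_\varepsilon(y)\eta_\varepsilon(y')\,(\tau_yu-\tau_{y'}u)^2\,dy\,dy'.\tag{3.1}$$

For $h\in H^1_+$ we have $\|h\|_\infty\lesssim\kappa^{-1/2}\|(D+\kappa)h\|_2$. So for every large $\kappa$, a Neumann series bounds $(L_{u^\varepsilon(t)}+\kappa)^{-1}:L^2_+\to H^1_+$ uniformly in $t$ and $\varepsilon$. Fix such a $\kappa$ and a function $f\in L^2_+$ with $\hat f$ supported in $(0,\Xi]$. Put
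$$m=m_\kappa(u^\varepsilon),\qquad\psi=1+m,\qquad h=(L_{u^\varepsilon}+\kappa)^{-1}f.$$
Then $m$ and $h$ are bounded in $H^1$, uniformly in $t$ and $\varepsilon$, and
$$Dm=\Pi(u^\varepsilon\psi)-\kappa m,\qquad Dh=\Pi(u^\varepsilon h)-\kappa h+f.\tag{3.2}$$

Pair (2.5) with $f$ and integrate in time. Since $u^\varepsilon\to u$ in $C_tL^2$, the terms on the left converge to the corresponding terms of (2.4). So $u$ is a Green solution provided that
$$\mathcal D_\varepsilon:=\int_0^T\Big|\int E^\varepsilon\,\partial_x(\psi\bar h)\,dx\Big|\,dt\longrightarrow0.\tag{3.3}$$

In case (a), $E^\varepsilon\to0$ in $L^{3/2}_{t,x}$. By (3.2) and the boundedness of $\Pi$ on $L^3$, the function $\partial_x(\psi\bar h)$ is bounded in $L^3_{t,x}$. This proves (3.3).

### 3.2 A trilinear estimate

For case (b) we may assume $s_1<s<\frac14$. Put
$$\gamma=\frac34+\frac s2,\qquad\beta=\frac1{2\gamma}-\frac12=\frac{1-2s}{2(3+2s)}.$$
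The condition $s>s_1$ says that $8s^2+14s-1>0$, that is, $2s>\beta$. Fix $\sigma\in(\beta/2,s)$.

Let $S(t)=e^{t\partial_x|D|}$. We use a smooth Littlewood–Paley decomposition $1=\sum P_N$ with $N\in\{1.1^k:k\ge0\}$. The symbol of $P_1$ is supported in $|\xi|\le1.1$. For $N>1$, that of $P_N$ is supported in $N/1.1\le|\xi|\le1.1N$. Define
$$\|v\|_{Y^r}=\sup_NN^r\Big(\|P_Nv\|_{L^\infty_tL^2_x}+\sup_{t\ne t'}\frac{\|P_N(S(-t)v(t)-S(-t')v(t'))\|_2}{N|t-t'|^\gamma}\Big).$$
Bounded Fourier multipliers act boundedly on $Y^r$, and
$$\|\tau_yv-v\|_{Y^\sigma}\lesssim|y|^{s-\sigma}\|v\|_{Y^s}.\tag{3.4}$$

**Lemma 3.1.** *A weak solution $u\in C([0,T];H^s)$ belongs to $Y^s$.*

*Proof.* Only the difference quotient with $0<t-t'\le1/N$ needs an argument. Let $1/p=1-s$.

For $N>1$, split $u=u_{\rm lo}+u_{\rm hi}$ at frequency $N/4$. Then $P_N(u^2)=P_NF$ with $F=u_{\rm hi}(u+u_{\rm lo})$. For $N=1$ take $F=u^2$. In both cases, the Hölder and Sobolev inequalities give $\|F\|_{L^\infty_tL^p_x}\lesssim N^{-s}$.

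Van der Corput's second derivative test, for integrals on $\mathbb R$ and for sums on $\mathbb T$, bounds the kernel of $S(t)P_N^2D^2$ by $CN^2|t|^{-1/2}$ when $|t|\le1/N$. Interpolating with the $L^2$ bound, this operator maps $L^p$ to $L^{p'}$ with norm $\lesssim N^2|t|^{s-1/2}$. Expanding the square, we obtain
$$\Big\|\int_{t'}^tS(-t_1)P_N\partial_xF(t_1)\,dt_1\Big\|_2^2\lesssim N^{2-2s}\int_{t'}^t\!\int_{t'}^t|t_1-t_2|^{s-1/2}\,dt_1\,dt_2\lesssim N^{2-2s}|t-t'|^{2\gamma}.$$
Duhamel's formula finishes the proof. ∎

**Lemma 3.2.** *If $N'\le\frac23N$, then*
$$\|P_Nv\,P_{N'}w\|_{L^2_{t,x}}\lesssim N^{\beta-\sigma}\|v\|_{Y^\sigma}\|w\|_{Y^\sigma}.$$

*Proof.* We first recall the estimate for free waves. Suppose $\hat f$ is supported in $|\xi|\ge0.9N$, $\hat g$ is supported in $|\xi|\le0.8N$, and $|I|\le1/N$. Then
$$\|S(t)f\cdot S(t)g\|_{L^2(I\times\mathbb M)}\lesssim N^{-1/2}\|f\|_2\|g\|_2.\tag{3.5}$$
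To see this, we may assume that $\hat f$ is supported on one half-line. At frequency $\xi$ the product is $\int e^{it\Omega(\eta)}\hat f(\xi-\eta)\hat g(\eta)\,d\eta$, where
$$\Omega'(\eta)=2|\eta|-2|\xi-\eta|\le-N/5$$
on the relevant interval of $\eta$. Its squared $L^2(I)$ norm is at most $CN^{-1}\int|\hat f(\xi-\eta)\hat g(\eta)|^2d\eta$. On $\mathbb R$ this follows from Plancherel's theorem in $t$. On $\mathbb T$ it is Ingham's upper bound for exponential sums with $N/5$-separated frequencies. Integrating in $\xi$ gives (3.5).

Now let $v$ and $w$ have norm one. Divide $[0,T]$ into $O(N^{1/\gamma})$ intervals $I$ of length at most $N^{-1/\gamma}$. On each $I$, approximate $S(-t)P_Nv(t)$ by its values at the left endpoints of $2^k$ equal subintervals, and telescope in $k$. This gives
$$S(-t)P_Nv(t)=\sum_{k\ge0}v_k(t),\qquad\|v_k(t)\|_2\lesssim N^{-\sigma}2^{-k\gamma},$$
with $v_k$ constant on each of the $2^k$ subintervals. Likewise $S(-t)P_{N'}w=\sum_lw_l$ with $\|w_l(t)\|_2\lesssim2^{-l\gamma}$. By (3.5) and $\gamma>\frac12$,
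$$\|P_Nv\,P_{N'}w\|_{L^2(I\times\mathbb M)}\lesssim N^{-\frac12-\sigma}\sum_{k,l}2^{\frac12\max(k,l)-(k+l)\gamma}\lesssim N^{-\frac12-\sigma}.$$
Square and sum over $I$. ∎

**Lemma 3.3.** *If $v_1,v_2,v_3\in Y^\sigma$ and $v_3,\Theta\in C_tH^1$, then*
$$\int_0^T\Big|\int v_1v_2v_3\,\Theta\,dx\Big|\,dt\lesssim\|\Theta\|_{L^\infty_tH^1}\prod_{j=1}^3\|v_j\|_{Y^\sigma}.$$

*Proof.* Normalize the four norms on the right to one, and decompose $v_j=\sum P_{N_j}v_j$. The assumption $v_3\in C_tH^1$ serves only to justify this expansion. In estimating one term we may assume $N=N_1\ge N_2\ge N_3$. We may also assume that $N$ is large, since Bernstein's inequality handles the other terms. Split $\Theta=\Theta_{\rm lo}+\Theta_{\rm hi}$ at frequency $N/10$.

We have $\|\Theta_{\rm hi}\|_2\lesssim N^{-1}$. By Bernstein's inequality, its contribution is $O(N^{-\sigma}N^{1/2}N^{1/2}N^{-1})=O(N^{-\sigma})$.

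The contribution of $\Theta_{\rm lo}$ vanishes unless the three frequencies can satisfy $|\xi_1+\xi_2+\xi_3|\le N/10$. This forces $N_2\gtrsim N$. It also forces $N_3\le\frac23N$, since otherwise every $|\xi_j|$ lies in $[0.605N,1.1N]$ and $|\xi_1+\xi_2+\xi_3|\ge0.11N$. By Lemma 3.2 the contribution is at most
$$\|P_{N_1}v_1\,P_{N_3}v_3\|_{L^2_{t,x}}\,\|P_{N_2}v_2\|_{L^2_{t,x}}\,\|\Theta_{\rm lo}\|_{L^\infty_{t,x}}\lesssim N^{\beta-2\sigma}.$$
For each $N$ there are $O(\log^2N)$ terms. Since $2\sigma>\beta$, the sum converges. ∎

### 3.3 Case (b)

For $g\in H^1_+$, Cauchy–Schwarz gives
$$\|\Pi(u^\varepsilon_-g)\|_\infty\le\int_{\xi>0}|\hat g(\xi)|\int_{-\xi<\eta\le0}|\hat u(\eta)|\,d\eta\,d\xi\lesssim\|u\|_{H^s}\int\langle\xi\rangle^{\frac12-s}|\hat g|\,d\xi\lesssim\|u\|_{H^s}\|g\|_{H^1}.$$
Using this in (3.2), with $g=m$ and $g=h$, we find
$$\partial_x(\psi\bar h)=i\big(u^\varepsilon_+-\overline{u^\varepsilon_+}\big)\,\psi\bar h+O_{L^\infty}(1),$$
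uniformly in $t$ and $\varepsilon$.

The bounded term contributes $o(1)$ to $\mathcal D_\varepsilon$, because $E^\varepsilon\to0$ in $L^1_{t,x}$. For the other term, insert (3.1) and apply Lemma 3.3 with
$$v_1=v_2=\tau_yu-\tau_{y'}u,\qquad v_3=u^\varepsilon_+-\overline{u^\varepsilon_+}=\operatorname{sgn}(D)u^\varepsilon,\qquad\Theta=\psi\bar h.$$
By (3.4) and Lemma 3.1, its contribution is $O(\varepsilon^{2(s-\sigma)})$. This proves (3.3), and Theorem 3 follows from Theorem 2. ∎

## 4. Proof of Theorem 1

### 4.1 Subsolutions and the iteration step

A *subsolution* is a pair of smooth real functions $(u,R)$ on $[0,T]\times\mathbb M$, with $u\in C^\infty_tH^\infty$, such that
$$u_t=\partial_x\big(|D|u-u^2-R\big),\qquad R\ge0,\tag{4.1}$$
and
$$[u,R]:=\|u\|_{C^1_{t,x}}+\|R\|_{C^1_{t,x}}+\sup x^2R<\infty.$$
The last term is omitted on $\mathbb T$.

Write $\mathcal L=\partial_t-\partial_x|D|$. If $(u,R)$ satisfies the equation in (4.1), then so does
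$$\big(u+G_x,\ \ R-\mathcal LG-2uG_x-G_x^2\big).\tag{4.2}$$

We say that a subsolution is *active on* a closed interval $J\subset(0,T]$ if $R=0$ for $t\notin J$. **On $\mathbb R$ we always require $T\in J$.**

**Proposition 4.1.** *There are constants $C,\lambda_*$, depending only on $T$, with the following property. Let $\lambda\ge\lambda_*$ be an integer. Let $(u,R)$ be a subsolution active on $J$, with $[u,R]\le\lambda$ and $\min J>3/\lambda$. Then there is a subsolution $(u^\sharp,R^\sharp)$ such that $u^\sharp=u$ and $R^\sharp=0$ whenever $\operatorname{dist}(t,J)>3/\lambda$, and, for every $t$,*
$$[u^\sharp,R^\sharp]\le\lambda^{400},\qquad\|R^\sharp(t)\|_1\le C\lambda^{-1},\tag{4.3}$$
$$\|(u^\sharp-u)(t)\|_2\le\big(2\|R(t)\|_1\big)^{1/2}+C\lambda^{-1/2},\tag{4.4}$$
$$\|(u^\sharp-u)(t)\|_{H^1}\le C\lambda^{102},\qquad\|(u^\sharp-u)(t)\|_{H^{-1}}\le C\lambda^{-1}.\tag{4.5}$$

In the proof, implicit constants depend only on $T$ and on the number of derivatives taken. Set
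$$X=\lambda^2,\qquad\mu=\lambda^{24},\qquad N=\lambda^{90}.$$

*Spatial weights.* On $\mathbb R$ let $\omega(x)=(1+x^2/X^2)^{-1}$. For $j=1,2$, let $\chi_j$ be a fixed smooth function of $x/X$ with values in $[0,1]$, equal to $1$ for $|x|\le jX$ and to $0$ for $|x|\ge(j+1)X$. On $\mathbb T$ let $\omega=\chi_1=\chi_2=1$. In both cases $\int\omega\lesssim\lambda^2$.

*Time cutoffs.* Let $J_j=\{t\in[0,T]:\operatorname{dist}(t,J)\le j/\lambda\}$. For $j=1,2,3$, choose a smooth $\zeta_j(t)\in[0,1]$, equal to $1$ on $J_{j-1}$ and to $0$ outside $J_j$, with $|\zeta_j^{(k)}|\lesssim\lambda^k$. On $\mathbb R$ we choose the $\zeta_j$ nondecreasing, which is possible because $T\in J$.

The next lemma controls the nonlocal terms.

**Lemma 4.2.** *Let $F$ be smooth, and supported in $|x|\le3X$ if $\mathbb M=\mathbb R$. For every integer $n\ge1$, pointwise,*
$$\big||D|F\big|\lesssim\lambda\|F\|_{C^2}\,\omega,\qquad\big|(|D|-D)(Fe^{inx})\big|\lesssim\lambda n^{-1}\|F\|_{C^3}\,\omega.$$

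*Proof.* The two left sides are bounded, respectively, by
$$\int|\xi||\hat F|\,d\xi\lesssim\|F\|_{H^2}\qquad\text{and}\qquad2\int_{\xi<-n}|\xi||\hat F|\,d\xi\lesssim n^{-1}\|F\|_{H^3}.$$
Since $\|F\|_{H^k}\lesssim\lambda\|F\|_{C^k}$, this settles $\mathbb T$ and the region $|x|\le6X$, where $\omega\gtrsim1$.

For $|x|>6X$ use the formula $|D|g(x)=-\pi^{-1}\int g(y)(x-y)^{-2}dy$, valid away from the support of $g$. It bounds the first quantity by $CXx^{-2}\|F\|_\infty$. After one integration by parts, it bounds the second by $Cn^{-1}Xx^{-2}\|F\|_{C^1}$. Finally, $Xx^{-2}\lesssim\omega$ in this region. ∎

### 4.2 Proof of Proposition 4.1

**Step 1: a small reserve of positivity.** Let $Z(t)=\int_0^t\zeta_3$, and apply (4.2) with $G=-\lambda^{-3}Z\omega$. The result is the pair $(\tilde u,R+p)$, where
$$\tilde u=u-\lambda^{-3}Z\omega',\qquad p=\lambda^{-3}\Big(\zeta_3\omega-Z|D|\omega'+2Zu\omega'-\lambda^{-3}Z^2(\omega')^2\Big).$$
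On $\mathbb T$ only the first term of $p$ is present.

On $\mathbb R$ we have $Z\le T\zeta_3$ and $|\omega'|\le\omega/X$. Moreover, $\omega$ is the real part of $(1-ix/X)^{-1}$, which has only positive frequencies. Hence $\big||D|\omega'\big|\le2\omega/X^2$. Since $|u|\le\lambda$, in both geometries and for large $\lambda$ we get
$$\tfrac12\lambda^{-3}\zeta_3\omega\le p\le2\lambda^{-3}\zeta_3\omega.\tag{4.6}$$
Also $\|p\|_{C^1}\lesssim1$, $\|\tilde u\|_{C^1}\le2\lambda$ and $\|(\tilde u-u)(t)\|_{H^1}\lesssim\lambda^{-4}$. For $t\notin J_3$ we have $\tilde u=u$.

We write $f\approx g$ if $|f-g|\lesssim\lambda^{-4}\zeta_3\omega$. By (4.6), such an error is much smaller than $p$. Let $Q=J_2\times\{|x|\le3X\}$ on $\mathbb R$, and $Q=J_2\times\mathbb T$ on $\mathbb T$. A function that is supported in $Q$ and is $O(\lambda^{-4})$ is $\approx0$.

**Step 2: amplitudes.** Extend $R$ by zero to $t<0$. Let $R_*$ be its convolution with a nonnegative spacetime mollifier at scale $\lambda^{-5}$ that uses only earlier times. Then
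$$0\le R_*\le\lambda,\qquad|R_*-R|\lesssim\lambda^{-4},\qquad|\nabla_{t,x}^kR_*|\lesssim\lambda^{5k-4}\le\lambda^{5k}(R_*+\lambda^{-4})\quad(k\ge1).$$
Define
$$b=\zeta_1\chi_1\,(R_*+\lambda^{-4})^{1/2},\qquad K=\lambda^6\zeta_2\chi_2.$$
By the chain rule, and because $\zeta_1R=R$,
$$|\nabla^k_{t,x}b|\lesssim\lambda^{\frac12+5k},\qquad|\partial_x(b^2)|\lesssim\lambda,\qquad b^2\approx\chi_1^2R.\tag{4.7}$$
We have $K=\lambda^6$ on the support of $b$. So, for large $\lambda$,
$$2|b_x|+2|\tilde ub|\le K.\tag{4.8}$$

**Step 3: the perturbation.** Fix $0\le\rho_0\in C_c^\infty(-1,1)$ with $\int\rho_0^2=4\pi$, and set
$$\rho(y)=\lambda^{10}\sum_{j\in\mathbb Z}\rho_0\big(\lambda^{20}(\lambda^4y-2\pi j)\big).$$
This function has period $2\pi\lambda^{-4}$. The mean of $\rho^2$ is $2$, while the mean $\bar\rho$ of $\rho$ is $O(\lambda^{-10})$. Let $\Gamma_1$ and $\Gamma_2$ be the primitives of $\rho-\bar\rho$ and $\rho^2-2$ that vanish at $0$. They are periodic, and for $k\ge0$,
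$$|\rho^{(k)}|\lesssim\lambda^{10}\mu^k,\qquad|\Gamma_1^{(k)}|+|\Gamma_2^{(k)}|\lesssim\lambda^{-4}\mu^k.$$

From now on $\rho,\Gamma_1,\Gamma_2$ are evaluated at $y=x+2Nt$. They thus travel at the group velocity of the phase $\phi=Nx+N^2t$. Put
$$a=b\rho,\qquad g=\tfrac14b^2\Gamma_2+\tfrac12K\Gamma_1,\qquad G=\frac aN\sin\phi+\frac{a^2}{4N^2}\sin2\phi-\frac gN.$$
These functions are supported in $Q$. They are well defined on $\mathbb T$ because $\lambda$ is an integer.

The first term of $G$ is the wave packet that cancels $R$. The second removes its second harmonic. The $\Gamma_2$ term removes the oscillation of $\rho^2$, and the $\Gamma_1$ term keeps the new error nonnegative.

Define $(u^\sharp,R^\sharp)$ by applying (4.2) to $(\tilde u,R+p)$:
$$u^\sharp=\tilde u+G_x,\qquad R^\sharp=R+p-\mathcal LG-2\tilde uG_x-G_x^2.\tag{4.9}$$
For $t\notin J_3$ we have $u^\sharp=u$ and $R^\sharp=0$. The bounds above give
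$$|\partial_t^j\partial_x^ka|+|\partial_t^j\partial_x^kg|\lesssim\lambda^{11}N^j\mu^{j+k},\qquad|\partial_t^j\partial_x^kG|\lesssim\lambda^{11}N^{2j+k-1},\tag{4.10}$$
and
$$G_x=a\cos\phi+O(\lambda^{-55}).\tag{4.11}$$

**Step 4: the new error.** We have $\mathcal L=(\partial_t+i\partial_x^2)-(|D|-D)\partial_x$. For $j=1,2$,
$$(\partial_t+i\partial_x^2)(fe^{ij\phi})=\big[i(j-j^2)N^2f+f_t-2jNf_x+if_{xx}\big]e^{ij\phi}.$$
We use this with $(j,f)=(1,a/N)$ and with $(j,f)=(2,a^2/(4N^2))$.

In both cases $\partial_x(fe^{ij\phi})=Fe^{ijNx}$ with $\|F(t)\|_{C^3}\lesssim\lambda^{11}\mu^3=\lambda^{83}$. By Lemma 4.2, the term containing $|D|-D$ is $O(\lambda^{-6}\omega)$. It vanishes for $t\notin J_2$, so it is $\approx0$.

In the first case, $a_t-2Na_x=(b_t-2Nb_x)\rho$, and both $b_t\rho/N$ and $a_{xx}/N$ are $O(\lambda^{-31})$. In the second case, the terms containing derivatives of $f$ are $O(\lambda^{22}\mu/N)=O(\lambda^{-44})$. Taking imaginary parts gives
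$$\mathcal L\Big(\frac aN\sin\phi\Big)\approx-2b_x\rho\sin\phi,\qquad\mathcal L\Big(\frac{a^2}{4N^2}\sin2\phi\Big)\approx-\frac{a^2}2\cos2\phi.\tag{4.12}$$

Lemma 4.2 also gives $N^{-1}|D|g_x=O(\lambda^{-6}\omega)$. In $g_t/N$, the terms in which the derivative falls on $b^2$ or $K$ are $O(\lambda^7/N)$. Hence
$$\mathcal L\Big(-\frac gN\Big)\approx-\frac{b^2}2(\rho^2-2)-K(\rho-\bar\rho).\tag{4.13}$$
Finally, by (4.11),
$$2\tilde uG_x+G_x^2\approx2\tilde ub\rho\cos\phi+\frac{a^2}2(1+\cos2\phi).\tag{4.14}$$

When we add (4.12)–(4.14), all terms containing $a^2=b^2\rho^2$ cancel. Using $K\bar\rho\approx0$ and (4.7), we conclude that
$$R^\sharp\approx(1-\chi_1^2)R+p+\rho\,\big(K+2b_x\sin\phi-2\tilde ub\cos\phi\big).$$
By (4.8), the last bracket lies between $0$ and $2K$. By (4.6), for large $\lambda$ the error hidden in $\approx$ is at most $p$ in absolute value. Therefore
$$0\le R^\sharp\le(1-\chi_1^2)R+4\lambda^{-3}\omega+2K\rho.\tag{4.15}$$

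**Step 5: the estimates.** The first term on the right of (4.15) vanishes on $\mathbb T$. On $\mathbb R$ its integral is at most $2\lambda/X$, because $x^2R\le\lambda$. The second term has integral $O(\lambda^{-1})$. The third has integral $O(\lambda^6X\bar\rho)=O(\lambda^{-2})$. Thus $\|R^\sharp(t)\|_1\lesssim\lambda^{-1}$.

On $\mathbb R$, (4.15) also gives $x^2R^\sharp\lesssim\lambda^{20}$. By (4.9), (4.10) and Lemma 4.2,
$$\|u^\sharp\|_{C^1}+\|R^\sharp\|_{C^1}\lesssim\lambda^{12}N^4=\lambda^{372}.$$
The largest bound here is the one for $|D|G_{xt}$. This proves (4.3).

An integration by parts and (4.7) give
$$\int a^2\,dx=2\int b^2\,dx-\int\partial_x(b^2)\,\Gamma_2\,dx\le2\|R(t)\|_1+C\lambda^{-2}+C\lambda\cdot\lambda^2\cdot\lambda^{-4}.$$
Together with (4.11) and Step 1, this proves (4.4).

Lastly, (4.10) gives $\|G_x\|_{H^1}\lesssim\lambda^{12}N=\lambda^{102}$ and $\|G_x\|_{H^{-1}}\lesssim\|G\|_2\lesssim\lambda^{-78}$. With Step 1, this proves (4.5). ∎

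### 4.3 From subsolutions to solutions

**Proposition 4.3.** *Let $(u_0,R_0)$ be a subsolution active on $J$, and let $\varepsilon>0$. There is a weak solution $u\in C([0,T];H^{s_0})$ such that $u(t)=u_0(t)$ whenever $\operatorname{dist}(t,J)\ge\varepsilon$, and*
$$\|u-u_0\|_{L^\infty_tH^{-1}}\le\varepsilon,\qquad\|u-u_0\|_{L^\infty_tL^2}\le\big(2\|R_0\|_{L^\infty_tL^1}\big)^{1/2}+\varepsilon.$$

*Proof.* Let $\lambda_0\ge\max(\lambda_*,[u_0,R_0])$ be an integer, and put $\lambda_{q+1}=\lambda_q^{400}$. Take $\lambda_0$ so large that $\sum_q3/\lambda_q<\min(\varepsilon,\min J)$.

Define $(u_{q+1},R_{q+1})$ by applying Proposition 4.1 to $(u_q,R_q)$ with $\lambda=\lambda_q$, enlarging the active interval by $3/\lambda_q$ at each step. By (4.3) the induction continues, and $\|R_{q+1}\|_{L^\infty_tL^1}\le C/\lambda_q$.

For $q\ge1$, (4.4) and (4.5) give
$$\|u_{q+1}-u_q\|_{L^\infty_tL^2}\lesssim\lambda_{q-1}^{-1/2},\qquad\|u_{q+1}-u_q\|_{L^\infty_tH^1}\lesssim\lambda_q^{102}=\lambda_{q-1}^{40800}.$$
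Since $-\frac12(1-s_0)+40800\,s_0<-0.09$, interpolation shows that $u_q$ converges in $C([0,T];H^{s_0})$ to some $u$.

Then $u_q^2\to u^2$ and $R_q\to0$ in $L^\infty_tL^1$. Passing to the limit in the time-integrated form of (4.1) shows that $u$ is a weak solution. The stated bounds follow by summing (4.4) and (4.5) and taking $\lambda_0$ large. ∎

### 4.4 The line

Let $v=\Phi_tf$ and $J=[T/2,T]$. For each large integer $\lambda$, Step 1 of §4.2 applied to $(v,0)$ gives a subsolution
$$(v_\lambda,p),\qquad v_\lambda=v-\lambda^{-3}Z\omega'.$$
It is active on $[T/3,T]$, and $v_\lambda=v$ for $t\le T/3$. The numbers $d_\lambda=\|v_\lambda(T)-v(T)\|_{H^{-1}}$ are positive and tend to zero.

Apply Proposition 4.3 with $\varepsilon<\min(d_\lambda/2,T/12)$. We obtain a weak solution $u\in C([0,T];H^{s_0})$ that equals $v$ on $[0,T/4]$ and satisfies
$$\tfrac12d_\lambda\le\|u(T)-v(T)\|_{H^{-1}}\le\tfrac32d_\lambda.$$
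Letting $\lambda\to\infty$ produces infinitely many distinct solutions. This proves Theorem 1(a) on $\mathbb R$.

### 4.5 The circle

**Lemma 4.4 (gluing).** *Let $v,w$ be smooth solutions on $I\times\mathbb T$ with the same mean, where $I$ is a compact interval. Let $d=\|v-w\|_{L^\infty(I;L^2)}$ and $\varepsilon>0$. There is a weak solution $u\in C(I;H^{s_0})$ that equals $v$ near the left endpoint of $I$, equals $w$ near the right endpoint, and satisfies*
$$\|u-v\|_{L^\infty(I;L^2)}\le C\big(d+(d/|I|)^{1/2}\big)+\varepsilon$$
*with an absolute constant $C$.*

*Proof.* Let $\vartheta(t)$ be smooth and nondecreasing, passing from $0$ to $1$ in the middle third of $I$, with $\vartheta'\lesssim1/|I|$. Let $F$ be the mean-zero spatial primitive of $w-v$, and put $c=\sup|F|\lesssim d$. Define
$$u_0=(1-\vartheta)v+\vartheta w,\qquad R_0=\vartheta(1-\vartheta)(v-w)^2+\vartheta'\,(c-F).$$
Because $(1-\vartheta)v^2+\vartheta w^2=u_0^2+\vartheta(1-\vartheta)(v-w)^2$, this is a subsolution. It is active on the middle third of $I$, and $\|R_0\|_{L^\infty_tL^1}\lesssim d^2+d/|I|$. Apply Proposition 4.3 on $I$, with tolerance $\min(\varepsilon,|I|/6)$. ∎

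Taking $v=\Phi_tf$ and letting $w$ range over all smooth solutions with the same mean proves Theorem 1(a) on $\mathbb T$.

For Theorem 1(b), let $v(t)=\Phi_tf_0$ and $w(t)=\Phi_{t-T}f_1$. By (WP), truncating the Fourier series of the data gives smooth solutions $v_n,w_n$, all with the same mean, such that
$$\|v_n-v\|_{C([0,T];L^2)}+\|w_n-w\|_{C([0,T];L^2)}\le8^{-n}.$$
For $n\ge2$ let $I_n=[2^{-n-1}T,2^{-n}T]$. Use Lemma 4.4 to glue

- $v_{n+1}$ to $v_n$ on $I_n$, with $\varepsilon=2^{-n}$;
- $v_2$ to $w_2$ on $[T/4,3T/4]$;
- $w_n$ to $w_{n+1}$ on $T-I_n$, with $\varepsilon=2^{-n}$.

Near each junction, the two adjacent pieces equal the same smooth solution. They therefore form a distributional solution $u\in C((0,T);L^2)$.

On $I_n$ we have $\|u(t)-v(t)\|_2\lesssim_T2^{-n}$, and on $T-I_n$ we have $\|u(t)-w(t)\|_2\lesssim_T2^{-n}$. So $u$ extends continuously in $L^2$ to $[0,T]$, with $u(0)=f_0$ and $u(T)=f_1$. The integrated equation extends to the endpoints by continuity. This completes the proof of Theorem 1. ∎

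By Theorems 2 and 3, every non-canonical solution constructed here violates the Green identity and lies outside $L^3([0,T]\times\mathbb M)$.
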